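\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\tr{\operatorname{tr}}
\def\Fix{\operatorname{Fix}}

\begin{document}

\title{Nonalgebraizable hyperbolic surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 32V40. Secondary 37F50, 32H02, 12H05}

\begin{abstract}
For every Bishop invariant $\gamma>1/2$, we show that there exist real analytic surfaces in $\C^2$ with a hyperbolic complex tangent which are not locally biholomorphic to any real algebraic surface. This answers a question of Gaussier and Merker. When $\gamma$ is not exceptional, every such surface is formally equivalent to an algebraic one, so that no formal invariant can detect the phenomenon. In this case we prove that a formal class consists of algebraizable surfaces if and only if it is the class of the quadric and the Brjuno condition holds. The obstruction is arithmetic. For an algebraizable surface, the traces of the small rigid cycles of the Moser--Webster map generate a field of finite transcendence degree. Combined with a theorem of Ax, this provides explicit families: the surface $w=\bar z^2-a\,\bar z\sin z$ is nonalgebraizable for all but countably many $a\in(0,2)$.
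\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A germ of real analytic submanifold of $\C^n$ is {\it algebraic} when it is cut out by Nash functions. It is {\it locally algebraizable} when a local biholomorphism maps it onto an algebraic germ. In this article we consider real surfaces $S\subset\C^2$. Totally real points present no difficulty. At a complex tangent with nondegenerate quadratic part, one has Bishop's equation [Bi1965]
\[
w=z\bar z+\gamma\,(z^2+\bar z^2)+{\rm O}(3),\qquad 0\le\gamma\le\infty,
\]
where $\gamma=\infty$ stands for $w=z^2+\bar z^2+{\rm O}(3)$. The point is {\it elliptic} if $\gamma<1/2$ and {\it hyperbolic} if $\gamma>1/2$. In the hyperbolic case an elementary change of coordinates gives
\begin{equation}\label{graph}
w=F(z,\bar z)=\bar z^2-a\,z\bar z+{\rm O}(3),\qquad a=1/\gamma=2\cos\pi\alpha,\quad 0<\alpha\le 1/2.
\end{equation}
We call such a germ a {\it hyperbolic surface}, and we denote by $Q_\gamma$ the quadric obtained by deleting the remainder. The surface is {\it exceptional} if $\alpha$ is rational. An irrational number $\alpha$, whose convergents have denominators $q_n$, is a {\it Brjuno number} if $\sum q_n^{-1}\log q_{n+1}<\infty$.

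\subsection{History of the question}
Huang, Ji and Yau [HJY2001] found the first strongly pseudoconvex hypersurface which is not algebraizable. Gaussier and Merker [GM2004] gave necessary conditions for tubes and rigid hypersurfaces, with many explicit examples. Forstneri\v c [Fo2004] showed by counting jets that most generic submanifolds of positive CR dimension are not algebraizable. A further obstruction is due to Gregorovi\v c and Kossovskiy [GK2024].

For surfaces, Moser and Webster [MW1983] proved that every elliptic germ with $\gamma>0$ has an algebraic normal form. For $\gamma=0$, Huang and Yin [HY2009] found infinitely many formal moduli, and most germs are not algebraizable. Gaussier and Merker pointed out in [GM2004, \S1.1] that no nonalgebraizable hyperbolic surface was known. We have found no answer to their question in the literature.

The difficulty is that a nonexceptional hyperbolic surface is always {\it formally} equivalent to an algebraic one [MW1983]. A count of jets is therefore of no use. It is known that the normalization may diverge. This was shown in [MW1983], and by Gong [Go2004] for surfaces formally equivalent to a quadric. Very recently, Chen [Ch2026] showed that divergence occurs in the formal class of $Q_\gamma$ for every irrational $\alpha$ which is not a Brjuno number; see [GS2026] for a survey. However, divergence only rules out one particular algebraic model, and the divergent example of [MW1983] is itself given by a polynomial. We have to rule out all algebraic models at once.

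\subsection{Presentation of the results}
Our main theorem determines the nonexceptional formal classes in which algebraizability is automatic.

\begin{theorem}\label{main}
Let $S$ be a nonexceptional hyperbolic surface. The following properties are equivalent.
\begin{itemize}
\item[\bf (1)] Every real analytic surface formally equivalent to $S$ is locally algebraizable.
\item[\bf (2)] The surface $S$ is formally equivalent to $Q_\gamma$, and $\alpha$ is a Brjuno number.
\end{itemize}
\end{theorem}

The implication $(2)\Rightarrow(1)$ is known (Theorem~\ref{GS} below). We prove the converse. It rests on a necessary condition for algebraizability, expressed through the holomorphic map $\sigma:(\C^2,0)\to(\C^2,0)$ which Moser and Webster attach to $S$. A {\it cycle} is a periodic orbit of $\sigma$ other than the origin. If its period is $p$, its {\it trace} is the trace of $d\sigma^p$ at any of its points. A cycle is {\it admissible} if it satisfies one of two transversality conditions, stated in \S2.3, which prevent it from moving in a continuous family.

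\begin{theorem}\label{obstruction}
If a hyperbolic surface is locally algebraizable, then the traces of the admissible cycles contained in some neighborhood of the origin generate a field of finite transcendence degree over $\Q$.
\end{theorem}

This condition usually fails. In \S2.2 we define {\it twisting} surfaces. They exist for every $\gamma\in(1/2,\infty]$, and a nonexceptional surface is twisting exactly when it is not formally equivalent to $Q_\gamma$. Fix a bidisc centered at the origin. Let $\mathcal B_k$ be the Banach space of bounded holomorphic functions on this bidisc which vanish to order at least $k$ at the origin.

\begin{theorem}\label{generic}
Let $w=F(z,\bar z)$ be a twisting surface and let $k$ be large enough. Then for all $G$ outside a meagre subset of $\mathcal B_k$, the surface $w=F(z,\bar z)+G(z,\bar z)$ is not locally algebraizable. In particular, nonalgebraizable hyperbolic surfaces exist for every $\gamma\in(1/2,\infty]$.
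\end{theorem}

Theorem~\ref{obstruction} also applies to surfaces given by elementary formulas.

\begin{theorem}\label{explicit}
Let $\psi(x)=x+b_2x^2+b_3x^3+\cdots$ have real coefficients, with $(b_2,b_3)\ne(0,0)$. Assume that $\psi$ is an algebraic function of $e^{\omega x}$ for some $\omega\in\C\setminus\{0\}$. Then for all $a\in(0,2)$ outside a countable set, the hyperbolic surface
\[
S_a:\qquad w=\bar z^2-a\,\bar z\,\psi(z)
\]
is not locally algebraizable. This holds for instance when $\psi(z)$ is $e^z-1$, $\sin z$, $\sinh z$, $\tan z$ or $\tanh z$.
\end{theorem}

Finally, the proof of Theorem~\ref{main} settles the corresponding problem in one complex variable.

\begin{corollary}\label{onevar}
For an irrational number $\alpha\in(0,1)$, the following properties are equivalent.
\begin{itemize}
\item[\bf (1)] $\alpha$ is a Brjuno number.
\item[\bf (2)] Every holomorphic germ $e^{2\pi i\alpha}\xi+{\rm O}(\xi^2)$ is holomorphically conjugate to an algebraic germ.
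\item[\bf (3)] Any two real analytic arcs in $\C$ crossing at the angle $\pi\alpha$ can be mapped onto two algebraic arcs by one local conformal map.
\end{itemize}
\end{corollary}

Two questions remain open. We do not determine which {\it exceptional} formal classes contain a nonalgebraizable surface. Nor can we decide Theorem~\ref{explicit} unconditionally for a prescribed value of $a$; see \S7.4.

\subsection{Organization of the paper}
Section~2 contains the background. In \S3 we prove Theorem~\ref{obstruction} and turn it into a category statement. In \S4 we construct small cycles for twisting surfaces. In \S5 we show that their traces vary independently, which gives Theorem~\ref{generic}. The formal class of the quadric requires a different construction, carried out in \S6. The explicit families are treated in \S7.

Several ingredients come from dynamics. Symmetric periodic orbits are a classical tool for reversible maps [De1976]. Small cycles as an obstruction to normalization go back to Birkhoff and to Cremer [Cr1928], and were used for hyperbolic surfaces in [Go2004]. The argument with polynomial families in Lemma~\ref{density} is due to Il'yashenko and P\'erez-Marco [PM2001]. For saddle-node foliations, nonalgebraizable germs were obtained by another method in [GT2010].

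\section{Preliminaries}

\subsection{The Moser--Webster involutions}
We recall the construction of [MW1983]. Let $P:(\R^2,0)\to(S,0)$ be a real analytic parametrization of a hyperbolic surface. Extend $P$ holomorphically to $(\C^2,0)$, and let $\rho$ be the conjugation of $\C^2$ which fixes $\R^2$. The extended map $P$ is a two-sheeted branched covering. We denote its deck involution by $\tau_1$, and we set
\[
\tau_2:=\rho\,\tau_1\rho,\qquad \sigma:=\tau_1\tau_2 .
\]
A biholomorphism between two surfaces induces a real analytic change of parameters. Its complexification conjugates the two pairs $(\tau_1,\tau_2)$.

For the graph \eqref{graph}, we use the complexified variables $(z,\zeta)$, so that $P=(z,F(z,\zeta))$. Then $\tau_1(z,\zeta)=(z,\zeta')$, where $\zeta'$ solves
\begin{equation}\label{deck}
\frac{F(z,\zeta')-F(z,\zeta)}{\zeta'-\zeta}=\zeta'+\zeta-az+{\rm O}(2)=0 .
\end{equation}
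In the same way, $\tau_2$ is the deck involution of $(\zeta,F^*(z,\zeta))$, where $F^*(z,\zeta):=\overline{F(\bar\zeta,\bar z)}$. By \eqref{deck}, $\tau_1$ depends holomorphically on $F$, and its $k$-jet at the origin depends only on the $(k+1)$-jet of $F$.

The fixed point sets $\Fix\tau_1=\{F_\zeta=0\}$ and $\Fix\tau_2=\{F^*_z=0\}$ are smooth curves which meet only at the origin. The eigenvalues of $d\sigma(0)$ are $\mu$ and $\mu^{-1}$, where
\[
\lambda:=e^{\pi i\alpha},\qquad \mu:=\lambda^2 .
\]

\subsection*{2.2.~Formal classes and twisting surfaces}\stepcounter{subsection}
We use two known results.

\begin{theorem}[{[MW1983]}]\label{MW}
Let $S$ be a nonexceptional hyperbolic surface. In suitable formal coordinates $(\xi,\eta)$, the map $d\tau_2(0)$ exchanges the two axes and $\sigma=(M(\xi\eta)\xi,M(\xi\eta)^{-1}\eta)$, with $M(0)=\mu$. The surface $S$ is formally equivalent to an algebraic surface
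\[
{\rm Im}\,w=0,\qquad {\rm Re}\,w=z\bar z+\big(\gamma+\delta({\rm Re}\,w)^s\big)(z^2+\bar z^2),\qquad \delta\in\{0,\pm1\}.
\]
One has $\delta=0$ if and only if $M$ is constant. If $\delta\neq0$, the formal class of $S$ is determined by a finite jet of $S$.
\end{theorem}

\begin{theorem}[{[GS2016]; see also [Go1994], [Ru2002]}]\label{GS}
If $\alpha$ is a Brjuno number, every real analytic surface formally equivalent to $Q_\gamma$ is biholomorphic to $Q_\gamma$.
\end{theorem}

\begin{definition}
A hyperbolic surface is {\it twisting} if there are holomorphic coordinates $(\xi,\eta)$, an integer $s\ge1$ and a constant $c\ne0$ such that $d\tau_2(0)$ exchanges the two axes and
\begin{equation}\label{twist}
\sigma(\xi,\eta)=\Big(\mu\,\xi\,\big(1+c(\xi\eta)^s\big),\ \mu^{-1}\eta\,\big(1-c(\xi\eta)^s\big)\Big)+{\rm O}(2s+2).
\end{equation}
\end{definition}

This property is preserved when terms of order at least $2s+3$ are added to $F$. By Theorem~\ref{MW}, a nonexceptional surface is twisting if and only if it is not formally equivalent to $Q_\gamma$.

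There is a twisting surface for every $\alpha\in(0,1/2]$. Indeed, take $P(\xi,\eta)=(\xi+\Lambda\eta,\xi\eta)$ with $\Lambda=\lambda e^{i\xi\eta}$. Then $\tau_1=(\Lambda\eta,\Lambda^{-1}\xi)$, $\tau_2=(\Lambda^{-1}\eta,\Lambda\xi)$ and $\sigma=(\Lambda^2\xi,\Lambda^{-2}\eta)$.

\subsection{Admissible cycles}
All cycles are taken in a small neighborhood of the origin, on which the involutions are defined. A cycle $O$ of period $p$ is {\it nondegenerate} if $1$ is not an eigenvalue of $d\sigma^p$ along $O$. It is {\it symmetric} if it contains a marked point $x_0\in\Fix\tau_2$.

A symmetric cycle is invariant under both involutions. Join each of its points to its images by $\tau_1$ and by $\tau_2$. This gives a connected graph, with one edge of each kind at each vertex and with a loop at $x_0$. The graph is therefore a path with a loop at each end. In other words, the points
\[
x_0,\quad x_1=\tau_1x_0,\quad x_2=\tau_2x_1,\quad\dots,\quad x_{p-1}
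\]
are distinct, and the next involution fixes $x_{p-1}$. We have $p\ge2$, since $x_0\notin\Fix\tau_1$. The word
\[
W:=\sigma^p\tau_2=\tau_1\tau_2\cdots\tau_1\qquad(2p-1\text{ letters})
\]
carries $x_0$ along the path and back. Near $x_0$ it is conjugate to $\tau_1$ or $\tau_2$ near a fixed point. So
\[
R_0:=d\tau_2(x_0),\qquad R_1:=dW(x_0)
\]
are {\it reflections}, that is, matrices with eigenvalues $1$ and $-1$. The trace of the cycle is $\tr(R_0R_1)$. We say that the symmetric cycle is {\it transversal} if the curves $\Fix\tau_2$ and $\Fix W$ cross transversally at $x_0$.

\begin{definition}
A cycle is {\it admissible} if it is nondegenerate, or if it is symmetric and transversal.
\end{definition}

For a given period, the points of nondegenerate cycles form a discrete set, and so do the marked points of transversal cycles. By the implicit function theorem, an admissible cycle persists under small perturbations of $(\tau_1,\tau_2)$. Its trace depends analytically on the perturbation.

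\section{Proof of Theorem~\ref{obstruction}}

\subsection{The field of definition}
Admissible cycles and their traces are preserved by conjugation, so we may assume that $S$ is algebraic. We choose a Nash parametrization $P$. The graph of $\tau_1$ lies in the two-dimensional Nash set $\{P(x)=P(x')\}$. Hence $\tau_1$ and $\tau_2$ are Nash maps, and they are semialgebraic on a small ball of rational radius. Their graphs are described by finitely many polynomials, whose coefficients generate a finitely generated subfield $\K\subset\R$.

Fix a period $p$ and a smaller ball $V$ of rational radius. Consider the points of the nondegenerate cycles of period $p$ contained in $V$, and the marked points of the transversal ones. By the Tarski--Seidenberg theorem [BCR1998], they form two semialgebraic sets defined over $\K$. These sets are discrete, hence finite.

The real and imaginary parts of the corresponding traces form a finite subset of $\R$, which is again semialgebraic and defined over $\K$. Such a set consists of roots of nonzero polynomials with coefficients in $\K$. So all the traces are algebraic over $\K$, a field which does not depend on $p$. \qed

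\subsection{A category lemma}
Consider a family of hyperbolic surfaces $S_G$ indexed by a real affine Banach space $\mathcal B$. We assume that, locally in $G$, the involutions are defined on a common neighborhood of the origin and depend real analytically on $G$.

\begin{lemma}\label{baire}
Assume that the following holds for a dense set of $G_0\in\mathcal B$. For every $N$ and every neighborhood $V$ of the origin, $S_{G_0}$ has $N$ admissible cycles in $V$ whose traces, viewed as germs at $G_0$ of functions of $G$, are algebraically independent over $\C$. Then the set of $G$ for which $S_G$ is locally algebraizable is meagre.
\end{lemma}

\begin{proof}
By Banach's category theorem [Ox1980, Ch.~16], a locally meagre set is meagre. So we may work in a small ball of $\mathcal B$.

For large $j$, let $Z_{N,j}$ be the set of $G$ such that the ball $\{|x|<1/j\}$ does not contain $N$ admissible cycles of $S_G$ with traces algebraically independent over $\Q$. By Theorem~\ref{obstruction}, it suffices to show that each $Z_{N,j}$ is meagre.

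Near a point $G_0$ as in the statement, $Z_{N,j}$ is contained in the union of the sets $\{\Pi(T_1,\dots,T_N)=0\}$. Here $T_1,\dots,T_N$ are the given traces, and $\Pi$ runs over the nonzero polynomials with rational coefficients. Each of these countably many sets is the zero set of a nonzero analytic function, and so is nowhere dense. Thus $Z_{N,j}$ is locally meagre on a dense open set, and hence it is meagre.
\end{proof}

\section{Small cycles of twisting surfaces}

\begin{lemma}\label{cycles}
A twisting surface has transversal symmetric cycles in every neighborhood of the origin.

Suppose moreover that, in the coordinates of \eqref{twist}, the constant $c$ is purely imaginary and the map $\varrho(\xi,\eta)=(\bar\eta,\bar\xi)$ commutes with $\tau_1$ and $\tau_2$. Then these cycles can be chosen in $\Fix\varrho$.
\end{lemma}

\begin{proof}
Set $A:={\rm diag}(\mu,\mu^{-1})$ and $X(\xi,\eta):=c(\xi\eta)^s(\xi,-\eta)$. The map $A$ is an isometry and commutes with $X$. For a large integer $q$, put
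\[
\varepsilon:=q^{-1/(2s)},\qquad \sigma_\varepsilon(x):=\varepsilon^{-1}\sigma(\varepsilon x).
\]
By \eqref{twist}, the points $y_j:=A^{-j}\sigma_\varepsilon^j(x)$ satisfy
\[
y_{j+1}=y_j+q^{-1}X(y_j)+{\rm O}(\varepsilon/q),
\]
uniformly as long as they remain bounded. This is an Euler scheme for the vector field $X$, whose flow is complete and has the time one map
\[
\Phi(\xi,\eta)=\big(\xi e^{c(\xi\eta)^s},\ \eta e^{-c(\xi\eta)^s}\big).
\]
Hence, for $x$ in a compact set, the points $y_0,\dots,y_q$ remain bounded, and $y_q\to\Phi(x)$ uniformly. We let $q\to\infty$ along a sequence such that $\mu^q\to1$. Then $\sigma_\varepsilon^q\to\Phi$ uniformly on compact sets.

The dilated curves $\varepsilon^{-1}\Fix\tau_2$ converge to a line $L=\{\xi=\kappa\eta\}$. We have $\kappa\ne0$, because $d\tau_2(0)$ exchanges the axes. A point $(\kappa\eta,\eta)\ne0$ of $L$ is sent into $L$ by $\Phi$ exactly when
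\begin{equation}\label{resonance}
\exp\big(2c\,\kappa^s\eta^{2s}\big)=1 .
\end{equation}
This equation has nonzero roots, and they are simple. So $L$ and $\Phi^{-1}(L)$ cross transversally at a nonzero point. Consequently, for large $q$, the curves $\Fix\tau_2$ and $\sigma^{-q}(\Fix\tau_2)$ cross transversally at a point $x_0\ne0$. The points $\sigma^jx_0$, $0\le j\le q$, are all ${\rm O}(\varepsilon)$.

Both $x_0$ and $\sigma^qx_0$ are fixed by $\tau_2$. It follows that the set $\{\sigma^jx_0,\ \tau_2\sigma^jx_0:0\le j\le q\}$ is invariant under both involutions. Thus $x_0$ is the marked point of a symmetric cycle of size ${\rm O}(\varepsilon)$, whose period $p$ divides $2q$.

The involution $\sigma^{-q}\tau_2\sigma^q=\sigma^{-2q}\tau_2$ is a word in $\tau_2$ and $W=\sigma^p\tau_2$. A vector fixed by $R_0$ and $R_1$ would therefore be tangent to both $\Fix\tau_2$ and $\sigma^{-q}(\Fix\tau_2)$. So it is zero, and the cycle is transversal.

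Under the additional assumption, $L$ is invariant under $\varrho$. On $L\cap\Fix\varrho$ the product $\xi\eta=|\xi|^2$ takes all positive values. As $c$ is purely imaginary, \eqref{resonance} has a solution which is a nonzero point of $\Fix\varrho$. The nearby intersection point of the dilated curves is unique, so it is fixed by $\varrho$ as well.
\end{proof}

\section{Proof of Theorem~\ref{generic}}

We take $k\ge2s+3$, so that all the surfaces $w=F+G$, $G\in\mathcal B_k$, are twisting. By Lemma~\ref{cycles}, each of them has infinitely many transversal symmetric cycles in every neighborhood of the origin. In view of Lemma~\ref{baire}, the theorem follows from the next statement, applied to each of these surfaces.

\begin{proposition}\label{independent}
Let $O_1,\dots,O_N$ be distinct transversal symmetric cycles of the surface $w=F(z,\bar z)$. Let $T_j(G)$ be the trace of the continuation of $O_j$ for the surface $w=F+G$. Then the germs $T_1,\dots,T_N$ at $0\in\mathcal B_k$ are algebraically independent over $\C$.
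\end{proposition}

\begin{proof}
{\it First step: complexification of the parameters.} Let $\mathcal P$ be the space of polynomials in $(z,\zeta)$ which vanish to order at least $k$ at the origin and whose degree is at most some large integer. For small $(H_1,H_2)\in\mathcal P\times\mathcal P$, we define $\tau_1$ by means of $F+H_1$, and $\tau_2$ by means of $F^*+H_2$. The traces become holomorphic functions of $(H_1,H_2)$.

The actual surfaces correspond to $H_2=H_1^*$. This is a real form of $\mathcal P\times\mathcal P$, and so a uniqueness set for holomorphic functions. It thus suffices to prove algebraic independence on $\mathcal P\times\mathcal P$.

\smallskip
{\it Second step: separation of the cycles.} Let $x_0$ be the marked point of $O_j$. Let $\mathcal H_j$ be the space of pairs $(H_1,H_2)$ such that:
\begin{itemize}
\item the $2$-jets of $H_1$ and $H_2$ vanish at every point of $O_1\cup\dots\cup O_N$ other than $x_0$;
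\item $H_1(x_0)=0$, $H_2(x_0)=0$ and $dH_2(x_0)=0$.
\end{itemize}
The degree being large, the remaining coefficients of the $2$-jets at $x_0$ can be prescribed arbitrarily.

By \eqref{deck}, a small perturbation in $\mathcal H_j$ does not change the action of the involutions on $O_1\cup\dots\cup O_N$. It does not change their differentials on this set either, except for $d\tau_2$ at $x_0$ and for $d\tau_1$ at $x_0$ and $x_1=\tau_1x_0$. Therefore, on $\mathcal H_1\oplus\dots\oplus\mathcal H_N$, the trace $T_j$ depends only on the $j$-th component. It remains to show that $T_j$ is not constant on $\mathcal H_j$.

\smallskip
{\it Third step: variation of one trace.} The involution $\tau_2$ preserves $\zeta$ and fixes the curve $\{F^*_z=0\}$. Hence
\[
R_0=\begin{pmatrix}-1&\beta\\0&1\end{pmatrix},\qquad \beta=-2F^*_{z\zeta}(x_0)/F^*_{zz}(x_0).
\]
By a small choice of $H_2$, which we keep fixed, we may assume that $\beta\ne0$.

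Since $x_0\notin\Fix\tau_1$, the map $P=(z,F)$ is locally invertible at $x_0$ and at $x_1$, and
\[
d\tau_1(x_0)=dP(x_1)^{-1}dP(x_0).
\]
As $dH_1(x_0)$ varies, $dP(x_0)$ is replaced by $dP(x_0)\,g$, where
\[
g=\begin{pmatrix}1&0\\u&v\end{pmatrix}
\]
and $(u,v)$ describes a neighborhood of $(0,1)$. In the word $W$, only the first and the last letter are affected. So $R_1$ is replaced by $g^{-1}R_1g$, and the trace becomes
\[
\tr(R_0\,g^{-1}R_1g)=\tr(gR_0g^{-1}R_1).
\]
The two eigenlines of $gR_0g^{-1}$ have slopes $u$ and $u+2v/\beta$. Thus $gR_0g^{-1}$ fills an open subset of the quadric of all reflections. This quadric is irreducible and lies in no affine plane of $\mathfrak{sl}_2(\C)$. The nonzero linear form $R\mapsto\tr(RR_1)$ is therefore not constant on that open subset.
\end{proof}

\section{The formal class of the quadric}

In this section $\alpha$ is irrational. We use surfaces built from two arcs, for which $\sigma$ splits into two maps of one variable.

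\subsection{Symmetric products of two arcs}
Let $\mathcal F$ be the affine Banach space of bounded holomorphic functions $f(\eta)=\lambda\eta+{\rm O}(\eta^2)$ on the unit disc. We write $\bar f$ for the series with conjugate coefficients. Let $S_f$ be the surface parametrized by
\[
P(\xi,\eta)=\big(\xi+f(\eta),\ \xi f(\eta)\big),\qquad(\xi,\eta)\in\R^2 .
\]
Eliminating $\xi$ and $\eta$ in the quadratic part shows that $S_f$ is hyperbolic, with $\gamma=1/|\lambda+\bar\lambda|$. The deck involution exchanges $\xi$ and $f(\eta)$, so $\tau_1=(f(\eta),f^{-1}(\xi))$ and
\[
\sigma=\big(g_f(\xi),\ f^{-1}\circ\bar f(\eta)\big),\qquad g_f:=f\circ\bar f^{-1}=\mu\xi+{\rm O}(\xi^2).
\]

Each $S_f$ is formally equivalent to $Q_\gamma$. To see this, let $\phi=\xi+\cdots$ be the unique formal series with $\phi\circ g_f=\mu\phi$. Since $\bar g_f=g_f^{-1}$, uniqueness gives $\bar\phi=\phi$. From $\phi\circ f=\mu\,\phi\circ\bar f$ we get
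\begin{equation}\label{straight}
\phi\circ f=\lambda h,\qquad \bar h=h .
\end{equation}
The formal map $(x+y,xy)\mapsto(\phi(x)+\phi(y),\phi(x)\phi(y))$ then sends $S_f$ onto the quadric $S_{\lambda\eta}$.

Let $O$ be a nonzero cycle of $g_f$, of period $p$ and multiplier $m\ne1$. Then $O\times\{0\}$ is a nondegenerate cycle of $\sigma$, with trace $m+\mu^{-p}$.

For $f$ in a bounded subset of $\mathcal F$, all these maps are defined and injective on a common disc. On this disc we have, with a uniform constant,
\begin{equation}\label{growth}
|g_f(\xi)|\le|\xi|\,(1+C|\xi|).
\end{equation}

\begin{proposition}\label{quadric}
If $\alpha$ is not a Brjuno number, then $S_f$ is not locally algebraizable for $f$ outside a meagre subset of $\mathcal F$.
\end{proposition}

\subsection{Variation and existence of cycles}

\begin{lemma}\label{vary}
Let $O_1,\dots,O_N$ be small nonzero cycles of $g_f$ such that the numbers $\max_{O_j}|\xi|$ are distinct. There is a real affine family $f_t\in\mathcal F$, $t\in\R^N$, with $f_0=f$, for which these sets remain cycles when $t$ is small. The multiplier of $O_j$ is a nonconstant analytic function of $t_j$ alone.
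\end{lemma}

\begin{proof}
Put $Y_j:=f^{-1}(O_j)=\bar f^{-1}(O_j)$. The sets $Y_j\cup\overline{Y_j}=f^{-1}(O_j\cup\overline{O_j})$ are pairwise disjoint, and the multiplier of $O_j$ is
\[
m_j=\prod_{\eta\in Y_j}f'(\eta)\big/\,\overline{f'(\bar\eta)} .
\]
Pick $\eta_j\in Y_j$. Choose a polynomial $U_j={\rm O}(\eta^2)$ vanishing on all the sets $Y_l\cup\overline{Y_l}$, whose derivative also vanishes there, except that $U_j'(\eta_j)=if'(\eta_j)$. Set $f_t:=f+\sum t_jU_j$.

The cycles are unchanged. The multiplier $m_j$ is multiplied by $(1+it_j)/(1-it_j)$ if $\bar\eta_j\in Y_j$, and by $1+it_j$ otherwise.
\end{proof}

We need two theorems on germs with multiplier $\mu=e^{2\pi i\alpha}$. Yoccoz [Yo1995] proved that the polynomial $\mu\xi+\xi^2$ is linearizable only if $\alpha$ is a Brjuno number. P\'erez-Marco [PM1993] proved that if
\begin{equation}\label{PM}
\sum q_n^{-1}\log\log q_{n+1}<\infty,
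\end{equation}
then every nonlinearizable germ has nonzero cycles in every neighborhood of the origin.

\begin{lemma}\label{density}
Assume that $\alpha$ is not a Brjuno number. Let $\mathcal O\subset\mathcal F$ be a ball with center $f_0$, and let $r>0$ be small. Then for some $f\in\mathcal O$, the map $g_f$ has a nonzero cycle in $\{|\xi|<r\}$.
\end{lemma}

\begin{proof}
We assume the contrary and distinguish two cases.

\smallskip
{\it First case: \eqref{PM} holds.} Then $g_f$ is linearizable for every $f\in\mathcal O$. Choose bounded holomorphic functions $A,B={\rm O}(\eta^2)$ such that the family $f_t:=f_0+tA+t^2B$ satisfies
\[
f_i=\lambda\eta+\eta^2,\qquad f_{-i}=\lambda\eta .
\]
For complex $t$, set
\[
g_t:=f_t\circ(\bar f_0+t\bar A+t^2\bar B)^{-1}.
\]
For real $t$ this is $g_{f_t}$. For $t=i$ it is $f_i(\lambda\xi)=\mu\xi+\mu\xi^2$.

Let $\xi+\sum_{n\ge2}\phi_n(t)\xi^n$ be the formal linearization of $g_t$. Give the weight $l-1$ to the coefficients of order $l$ of $f_t$ and of $\bar f_0+t\bar A+t^2\bar B$. Then $\phi_n$ is a polynomial of weight $n-1$ in these coefficients. So it has degree at most $2(n-1)$ in $t$.

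The linearization converges for all small real $t$. By Baire's theorem, there are a real interval and a constant $C_1$ such that $|\phi_n(t)|\le C_1^n$ on this interval for all $n$. Bernstein's inequality for polynomials gives $|\phi_n(i)|\le C_2^n$ for some $C_2$. So $\mu\xi+\mu\xi^2$ is linearizable, which contradicts the theorem of Yoccoz.

\smallskip
{\it Second case: \eqref{PM} fails.} The series $\sum q_n^{-1}\log q_n$ always converges. Hence $\log q_{n+1}\ge q_n^2$ for infinitely many $n$, and there are arbitrarily large integers $q$ with
\[
|\mu^q-1|\le2\pi e^{-q^2}.
\]
By \eqref{growth}, there is $c_0>0$ such that, for all $f\in\mathcal O$ and all large $q$, the first $q$ iterates of $g_f$ map $\{|\xi|<c_0/q\}$ into $\{|\xi|<2c_0/q\}$.

On the first of these discs, consider $u(\xi):=(g_f^q(\xi)-\xi)/\xi$. It is bounded by $3$, it has no zeros by our assumption, and $u(0)=\mu^q-1$. Harnack's inequality, applied to $\log(3/|u|)$, gives $|u|\le C_3e^{-q^2/3}$ for $|\xi|\le c_0/(2q)$. Let $b(f)$ be the coefficient of $\xi^{q+1}$ in $g_f^q$. By Cauchy's inequality,
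\begin{equation}\label{small}
\sup_{f\in\mathcal O}|b(f)|\le C_3\,(2q/c_0)^q\,e^{-q^2/3}\longrightarrow0 .
\end{equation}

Now take $f=f_0+i\lambda\delta\,\eta^{q+1}$, where $\delta$ is half the radius of $\mathcal O$. A direct computation gives
\[
g_f-g_{f_0}=2i\delta\lambda^{q+2}\,\xi^{q+1}+{\rm O}(\xi^{q+2}).
\]
Consequently, for large $q$,
\[
|b(f)-b(f_0)|=2\delta\,\Big|\sum_{j=0}^{q-1}\mu^{jq}\Big|\ge\delta q .
\]
This contradicts \eqref{small}.
\end{proof}

\subsection{Proof of Proposition~\ref{quadric}}
We work in a ball of $\mathcal F$. For small $r>0$, consider the set of $f$ such that $g_f$ has a nonzero cycle in $\{|\xi|<r\}$ with multiplier different from $1$. This set is open. It is dense by Lemma~\ref{density} and by Lemma~\ref{vary} with $N=1$.

By Baire's theorem, a dense set of $f$ have such cycles in every neighborhood of the origin. For these $f$, Lemma~\ref{vary} provides arbitrarily many small nondegenerate cycles whose multipliers are algebraically independent functions of $f$. The same is then true of the traces $m+\mu^{-p}$, and Lemma~\ref{baire} applies. \qed

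\subsection{Proof of Theorem~\ref{main}}
Property (2) implies (1) by Theorem~\ref{GS}. Suppose that (2) fails.

If $S$ is not formally equivalent to $Q_\gamma$, it is twisting, and its formal class is determined by a finite jet. Theorem~\ref{generic}, with $k$ large, gives a nonalgebraizable surface in this class.

Otherwise $S$ is formally equivalent to $Q_\gamma$ and $\alpha$ is not a Brjuno number. Proposition~\ref{quadric} then gives a nonalgebraizable surface $S_f$ formally equivalent to $S$. \qed

\subsection{Proof of Corollary~\ref{onevar}}
The arguments of this section apply to every irrational $\alpha\in(0,1)$. If $\alpha$ is a Brjuno number, every germ with multiplier $\mu$ is linearizable, by Brjuno's theorem (see [Yo1995]). This gives (2). Two arcs as in (3) can be brought to the form $\R$ and $f(\R)$ with $f\in\mathcal F$. The series $\phi$ then converges, and it straightens both arcs by \eqref{straight}. This gives (3).

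Suppose that $\alpha$ is not a Brjuno number. The proofs of Proposition~\ref{quadric} and Lemma~\ref{baire} provide $f$ such that, in every neighborhood of the origin, the multipliers of the nondegenerate cycles of $g_f$ generate a field of infinite transcendence degree. By the argument of \S3.1, the germ $g_f$ is not conjugate to an algebraic germ. So (2) fails.

Finally, $g_f$ is the product of the Schwarz reflections in $f(\R)$ and in $\R$. The Schwarz reflection in an algebraic arc is algebraic, so (3) fails too. \qed

\section{Explicit families of nonalgebraizable surfaces}

\subsection{A recurrence relation}
Let $\psi$ and $S_a$ be as in Theorem~\ref{explicit}. The involutions are
\[
\tau_1(z,\zeta)=(z,\ a\psi(z)-\zeta),\qquad\tau_2(z,\zeta)=(a\psi(\zeta)-z,\ \zeta).
\]
So $\sigma=\Theta^2$, where $\Theta(z,\zeta):=(\zeta,a\psi(\zeta)-z)$. A cycle of period $p$ gives a $2p$-periodic solution of
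\begin{equation}\label{rec}
x_{n+1}+x_{n-1}=a\,\psi(x_n),
\end{equation}
and its trace is
\begin{equation}\label{trace}
T=\tr\prod_{n=1}^{2p}\begin{pmatrix}0&1\\-1&a\psi'(x_n)\end{pmatrix}.
\end{equation}

\begin{lemma}\label{real}
For all nonexceptional $a$, with at most two exceptions, $S_a$ has transversal symmetric cycles contained in $\R^2$ in every neighborhood of the origin.
\end{lemma}

\begin{proof}
We conjugate $\Theta$, up to terms of order four, to
\[
N(\xi,\eta)=(\lambda\xi e^{c\xi\eta},\ \lambda^{-1}\eta e^{-c\xi\eta}).
\]
The conjugating map has the form $(X,X\circ N)$, where
\[
X=\xi+\eta+p_1(\xi^2+\eta^2)+p_0\,\xi\eta+p_2(\xi^3+\eta^3)
\]
must satisfy $X\circ N+X\circ N^{-1}=a\psi(X)+{\rm O}(4)$.

The quadratic terms give $p_1=ab_2/(a^2-a-2)$ and $p_0=2ab_2/(2-a)$. The terms in $\xi^3$ and $\eta^3$ determine a real number $p_2$. The terms in $\xi^2\eta$ and $\xi\eta^2$ give
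\[
c\,(\lambda-\lambda^{-1})=a\left(3b_3+\frac{2a(2a+1)\,b_2^2}{(2-a)(a+1)}\right).
\]
So $c$ is purely imaginary, and it vanishes for at most two values of $a\in(0,2)$.

The conjugation $(z,\zeta)\mapsto(\bar z,\bar\zeta)$ commutes with $\tau_1$ and $\tau_2$. In the new coordinates it reads $(\xi,\eta)\mapsto(\bar\eta,\bar\xi)$. The map $d\tau_2(0)$ exchanges the axes, since $\tau_2$ conjugates $\sigma$ to $\sigma^{-1}$. Thus \eqref{twist} holds with $s=1$ and with the constant $2c$, and Lemma~\ref{cycles} applies.
\end{proof}

\subsection{Algebraic independence of the traces}
We use the following theorem of Ax [Ax1971]. {\it If $d\ge1$ analytic functions $y_1,\dots,y_d$ of one variable are linearly independent over $\Q$ modulo constants, then the field $\C(y_1,\dots,y_d,e^{y_1},\dots,e^{y_d})$ has transcendence degree at least $d+1$ over $\C$.}

Let $\chi(u)=\sum\chi_nu^n$ be the inverse of $\psi$, defined on a small disc $\{|u|<r\}$, and set $J:=\chi((-r,r))$. By hypothesis, $E(u):=e^{\omega\chi(u)}$ is an algebraic function. So is $\psi'(\chi(u))=\omega E(u)/E'(u)$.

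The functions $E(u)E(-u)^{\pm1}$ are algebraic as well. Hence neither of the functions $\chi(u)\pm\chi(-u)$ can be a nonconstant polynomial. It follows that
\begin{equation}\label{parity}
\begin{aligned}
&\chi_n\ne0\ \text{ for infinitely many odd }n,\\
&\chi_n\ne0\ \text{ for infinitely many even }n,\ \text{ unless $\psi$ is odd}.
\end{aligned}
\end{equation}

\begin{proposition}\label{ax}
Consider $N$ nonzero periodic solutions of \eqref{rec} with values in $J$, depending real analytically on $a$ in an open interval $I\subset(0,2)$. Assume that no two of them differ only by a shift of the index, a reversal of the index and a sign. Then their traces $T_1(a),\dots,T_N(a)$ are algebraically independent over $\C$.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the finite set of nonzero functions of $a$ which occur as terms of these solutions. When $\psi$ is odd, we keep only one function from each pair $\pm v$. For $v\in\mathcal V$, put $\ell_v:=a\psi(v)$, so that $v=\chi(\ell_v/a)$.

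By \eqref{rec}, $\ell_v$ is an integer combination of elements of $\mathcal V$. The functions $\ell_v$ are nonzero and pairwise distinct. When $\psi$ is odd, they are distinct even up to sign.

\smallskip
{\it First step: application of Ax's theorem.} Choose $y_1,\dots,y_d\in\mathcal V$ forming a basis, modulo constants, of the $\Q$-span of $\mathcal V$. Each $\ell_v$ is a real affine function of $y=(y_1,\dots,y_d)$. Therefore $e^{\omega y_i}=E(\ell_{y_i}/a)$ is algebraic over $\C(a,y)$. By Ax's theorem, the $d+1$ functions $a,y_1,\dots,y_d$ are algebraically independent over $\C$. This is also true if $d=0$.

We now regard $(a,y)$ as independent variables on the connected open set
\[
\Omega:=\{(a,y)\in\C^{d+1}:\ |\ell_v(y)|<r|a|\ \text{ for all }v\in\mathcal V\}.
\]
It contains the arc $\{(a,y(a)):a\in I\}$, which lies in no algebraic hypersurface. So we have the following principle:
\begin{equation}\label{principle}
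\text{a Nash function on $\Omega$ which vanishes on the arc vanishes identically.}
\end{equation}

\smallskip
{\it Second step: $\mathcal V$ is linearly independent over $\Q$ modulo constants.} Suppose that $\sum k_vv$ is constant, with integers $k_v$ not all zero. The Nash function $\prod E(\ell_v(y)/a)^{k_v}$ is constant on the arc, hence on $\Omega$. So $\sum k_v\chi(\ell_v(y)/a)$ is constant on $\Omega$. Expanding in powers of $1/a$, we obtain
\begin{equation}\label{power}
\sum_{v\in\mathcal V}k_v\,\ell_v(y)^n\equiv0\qquad\text{whenever }\chi_n\ne0 .
\end{equation}
Choose a real point $y$ at which no $\ell_v$ vanishes, and at which $|\ell_v|=|\ell_{v'}|$ only if $\ell_v\equiv\pm\ell_{v'}$. Among the $v$ with $k_v\ne0$, consider those for which $|\ell_v(y)|$ is largest.

If there is only one, \eqref{power} fails for large $n$. Otherwise there are exactly two, say $v$ and $v'$, with $\ell_{v'}=-\ell_v$, and $\psi$ is not odd. By \eqref{parity}, we may let $n\to\infty$ in \eqref{power} through odd values and through even values. This gives $k_v-k_{v'}=k_v+k_{v'}=0$, a contradiction.

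Thus $\mathcal V=\{y_1,\dots,y_d\}$. Each term $x_n$ of each solution is either zero or one of the independent variables $y_i$, up to a sign if $\psi$ is odd.

\smallskip
{\it Third step: different solutions involve different variables.} Suppose that two solutions $x$ and $x'$ satisfy $x_n=\epsilon x'_m\ne0$, where $\epsilon=1$, or $\epsilon=\pm1$ if $\psi$ is odd. By \eqref{rec},
\[
x_{n-1}+x_{n+1}=\epsilon\,(x'_{m-1}+x'_{m+1})\ne0 .
\]
By the second step, the two summands agree up to their order. Two consecutive terms determine a solution. So $x$ and $\epsilon x'$ differ by a shift, possibly combined with a reversal, which is excluded.

\smallskip
{\it Fourth step: each trace depends on its variables.} For one of the solutions, consider the linear forms $\ell_n(y):=x_{n+1}+x_{n-1}$. In \eqref{trace}, replace $\psi'(x_n)$ by $\psi'(\chi(\ell_n(y)/a))$. This extends the trace to a Nash function $T(a,y)$ on $\Omega$.

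We have $\psi'(\chi(u))=1+\nu u^e+\cdots$ with $\nu\ne0$. Here $e=1$ if $b_2\ne0$, and $e=2$ otherwise. Fix a nonexceptional value $a=2\cos\pi\alpha$. At $y=0$, the derivative of \eqref{trace} with respect to any one of the entries $a\psi'(x_n)$ equals $\sin(2p\pi\alpha)/\sin\pi\alpha$, which is nonzero. So
\[
T(a,y)=T(a,0)+\frac{\sin(2p\pi\alpha)}{\sin\pi\alpha}\;\nu\,a^{1-e}\sum_{n=1}^{2p}\ell_n(y)^e+{\rm O}(|y|^{e+1}).
\]
If $e=2$, the sum is a nonzero sum of squares of real linear forms. If $e=1$, then $\psi$ is not odd, and the sum equals $2\sum x_n$, a nonempty combination of variables with positive coefficients. In both cases $T(a,\cdot)$ is not constant.

\smallskip
By \eqref{principle}, a polynomial relation between $T_1,\dots,T_N$ on the arc would hold on all of $\Omega$. This is impossible, because for fixed $a$ these are nonconstant functions of disjoint sets of variables.
\end{proof}

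\subsection{Proof of Theorem~\ref{explicit}}
Consider the real transversal symmetric cycles of the surfaces $S_a$ whose coordinates lie in $J$. By the implicit function theorem and the Lindel\"of property, they all belong to countably many analytic families, each defined over an interval of values of $a$.

Take finitely many of these families, with traces $T_1,\dots,T_N$, and a polynomial $\Pi$ with rational coefficients. On their common interval, the function $\Pi(T_1(a),\dots,T_N(a))$ either vanishes identically or has countably many zeros. We remove from $(0,2)$ all the zeros arising in the second case. We also remove the exceptional values of $a$, and the values excluded in Lemma~\ref{real}. In total, a countable set has been removed.

Let $a_0$ be a remaining value, let $V$ be a neighborhood of the origin, and let $N\ge1$. By Lemma~\ref{real}, $V$ contains $N$ real transversal symmetric cycles of $S_{a_0}$ for which the numbers $\max_n|x_n|$ are distinct. The families through these cycles satisfy the hypothesis of Proposition~\ref{ax}. By the choice of $a_0$, the numbers $T_1(a_0),\dots,T_N(a_0)$ are algebraically independent over $\Q$. By Theorem~\ref{obstruction}, $S_{a_0}$ is not locally algebraizable. \qed

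\subsection{Two remarks}
First, the transcendence of $\psi$ is not an obstruction by itself. Put $\varphi:=a\psi$. The local biholomorphism
\[
(z',w')=\Big(e^z,\ 2e^{\varphi(z)/2}\cosh\sqrt{w+\varphi(z)^2/4}\,\Big)
\]
maps $S_a$ onto the surface $w'=\bar z'+e^{\varphi(\log z')}/\bar z'$. For $\psi(x)=\frac12\log(2e^x-1)$, this surface is algebraic whenever $a$ is rational.

Second, the countable set in Theorem~\ref{explicit} appears because Ax's theorem concerns functions rather than numbers. To treat a prescribed value such as $a=1/2$ along the same lines, one would replace it by Schanuel's conjecture, which is unproved.

\end{document}
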